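\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumitem,hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{fact}[theorem]{Fact}
\newtheorem*{projlemma}{Projection Lemma}
\newtheorem*{hidelemma}{Hiding Lemma}
\theoremstyle{definition}
\newtheorem{definition}{Definition}

\newcommand{\NP}{\mathsf{NP}}
\newcommand{\LS}{\mathrm{LS}}
\newcommand{\Cut}{\mathrm{Cut}}
\newcommand{\Las}{\mathrm{Las}}
\newcommand{\Ind}{\mathrm{Ind}}
\newcommand{\RefF}{\mathrm{Ref}}
\newcommand{\bw}{\mathsf{bw}}
\newcommand{\res}{\mathsf{res}}
\newcommand{\cut}{\mathsf{cut}}
\newcommand{\dec}{\mathrm{dec}}
\newcommand{\calH}{\mathcal{H}}
\newcommand{\E}{\mathbf{E}}
\newcommand{\pE}{\widetilde{\mathbf{E}}}
\newcommand{\one}{\mathbf{1}}

\title{Automating Lov\'asz--Schrijver is $\NP$-Hard}
\author{Claude}
\date{Autonomous unpublished manuscript}

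\begin{document}
\maketitle

\begin{abstract}
We prove two results about dag-like lift-and-project refutations of CNF formulas.
\begin{enumerate}[label=(\arabic*)]
\item Unless $\mathsf{P}=\NP$, neither the Lov\'asz--Schrijver system $\LS$ nor its semidefinite version $\LS_+$ is automatable. It is $\NP$-hard to tell formulas with short Resolution refutations from formulas that need exponentially many lines in $\LS_+$, even if $\LS_+$ is extended with Cutting Planes inferences and with cuts of any constant degree.
\item Some explicit $N$-variate formulas need exponentially many lines even if each step may add any linear inequality that has a sum-of-squares certificate of degree $N^{\Omega(1)}$ from the lines derived so far.
\end{enumerate}
Both results come from new lifting theorems. They build on the many-party analysis of the column-index gadget that G\"o\"os, Koroth, Mertz, and Pitassi (STOC 2020) devised for Cutting Planes. We show that this analysis yields substitutions of literals for variables, and these preserve the degree of an inference.
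\end{abstract}

\setcounter{tocdepth}{2}
\tableofcontents
\newpage

\section{Introduction}

Lov\'asz and Schrijver~\cite{LS91} gave a general way to tighten the linear relaxation of a 0/1 program. One multiplies known inequalities by literals, optionally adds squares, and keeps those combinations in which the quadratic terms cancel. Repeating this step gives the proof systems $\LS$ and $\LS_+$~\cite{Pud99,GHP02}. A solver cannot afford to generate every cut, so it has to choose. We ask whether it can choose nearly as well as possible. The standard formalization is due to Bonet, Pitassi, and Raz~\cite{BPR00}.

\begin{quote}
\textbf{\emph{Automatability.}} A proof system is \emph{automatable} if some algorithm refutes every unsatisfiable CNF formula in that system, in time polynomial in the size of the formula and of its smallest refutation.
\end{quote}

\emph{Algorithms.} For $N$ variables, one can optimize over the result of $r$ complete rounds of cuts in time $N^{O(r)}$, up to numerical precision in the semidefinite case~\cite{LS91}. This does not find short refutations, because a short refutation may have many rounds with few cuts in each.

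\emph{Hardness.} Atserias and M\"uller~\cite{AM20} proved that automating Resolution is $\NP$-hard. G\"o\"os, Koroth, Mertz, and Pitassi~\cite{GKMP20} extended this to Cutting Planes. Similar theorems are known for Nullstellensatz and Polynomial Calculus~\cite{RGN21}, $k$-DNF Resolution~\cite{Gar20}, and OBDD proofs~\cite{IR22}. For $\LS$ and $\LS_+$ we know only of indirect evidence. Both simulate Resolution, so automating either would solve parity and mean-payoff games in polynomial time~\cite{AMa11,BPT14}.

\paragraph{This work.}
For a long time, lower bounds for these systems concerned rank~\cite{BGH06}, static or tree-like proofs~\cite{GHP02,BPS07,PS12,GP18}, or a weaker family of cuts~\cite{Das05}. Recently Sheshadri~\cite{She26} proved exponential lower bounds for dag-like $\LS_+$ on particular families, including the clique--coloring formulas. His bounds allow products of two derived lines and semantic Cutting Planes inferences. We go further in two directions.
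\begin{itemize}[leftmargin=15mm]
\item[(\S\ref{sec:res1})] Automating $\LS$ or $\LS_+$ is $\NP$-hard. This follows from a general theorem that turns \emph{any} Resolution block-width lower bound into a length lower bound for these systems.
\item[(\S\ref{sec:res2})] Exponential dag-like lower bounds hold when the degree of the cuts is raised from two to a fixed power of the number of variables.
\end{itemize}

\subsection{Lov\'asz--Schrijver}\label{sec:ls}

A \emph{line} is an affine function $L$ with real coefficients, read as the inequality $L\geq0$. A \emph{literal} is a function $v$ or $1-v$, for a variable $v$. The \emph{axioms} of a CNF formula are all the literals and, for each clause, the sum of its literals minus~$1$. A \emph{refutation} is a sequence of lines that ends with $-1$, in which each line is an axiom or is derived from earlier lines. Its \emph{length} is the number of lines. A line may be used any number of times. Throughout, polynomials are regarded as functions on the boolean cube.

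\begin{itemize}
\item In $\LS$ one may derive $L$ if $L=\sum_s c_sA_sB_s$, where $c_s\geq0$, each $A_s$ is an earlier line, and each $B_s$ is a literal.
\item In $\LS_+$ the sum may also contain squares of affine functions.
\item In \emph{semantic Cutting Planes} one may derive $L$ if it holds at every boolean point where two chosen earlier lines hold.
\end{itemize}
Some authors list the quadratic inequalities of an $\LS$ or $\LS_+$ proof as separate lines~\cite{GHP02}. Only linear lines are ever multiplied, so deleting the quadratic ones gives a refutation in our format.

We prove lower bounds for a system that contains all of these.

\begin{definition}[Cuts of degree $d$]
In $\Cut(d)$ one may derive $L$ if there are polynomials $P_1,P_2,\ldots$, finitely many and each of degree at most $d$, such that
\begin{enumerate}[label=(\roman*)]
\item each $P_s$ has at most $d$ earlier lines, its \emph{premises}, such that $P_s\geq0$ at every boolean point that satisfies them; and
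\item $L\geq0$ at every boolean point where $\sum_sP_s\geq0$.
\end{enumerate}
The polynomials $P_s$ do not count towards the length.
\end{definition}

Already $\Cut(2)$ contains $\LS_+$, products of two earlier lines, and semantic Cutting Planes. Every fixed level of the Sherali--Adams or Lasserre~\cite{Las01} hierarchy, applied to the lines derived so far, gives cuts that are single steps of $\Cut(d)$ for some constant $d$.

Our upper bounds are for Resolution, which $\LS$ simulates with small integer coefficients. To see this, resolve $A\lor v$ with $B\lor\bar v$, and let $a,b,c$ be the sums of the literals of $A$, $B$, and $A\lor B$. Then $c-a$ and $c-b$ are sums of literals, and
\[
c-1~=~(a+v-1)(1-v)+(b-v)\,v+(c-a)(1-v)+(c-b)\,v .
\]

\subsection{Automatability result}\label{sec:res1}

\begin{theorem}[Automatability]\label{thm:main}
Fix $d\geq2$. Given an $n$-variate 3-CNF formula $F$, one can compute in polynomial time an unsatisfiable CNF formula $\mathcal{A}(F)$ with the following properties.
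\begin{itemize}
\item For satisfiable $F$, it has a Resolution refutation of length $n^{O(1)}$.
\item For unsatisfiable $F$, each of its $\Cut(d)$ refutations has length $2^{n^{\Omega(1)}}$.
\end{itemize}
\end{theorem}

Suppose $\LS$ or $\LS_+$ were automatable. Run the algorithm on $\mathcal{A}(F)$ for as long as the first case requires. For large $n$ it finishes within this polynomial time bound exactly when $F$ is satisfiable, so $\mathsf{P}=\NP$. The same argument applies to every system that polynomially simulates Resolution and is polynomially simulated by some $\Cut(d)$. It also shows that the minimum refutation length is $\NP$-hard to approximate within a factor $2^{N^{\varepsilon}}$ on formulas of size $N$, for some $\varepsilon>0$.

\subsection{High-degree result}\label{sec:res2}

The second result lets the degree grow, provided that nonnegativity is certified by squares. The system $\Las(D)$ has the semantic Cutting Planes rule. In addition it may derive $L$ whenever
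\begin{equation}\label{eq:las}
L~=~\sum_s Q_s^2\,A_sB_s ,
\end{equation}
where $\deg Q_s\leq D$ and each of $A_s,B_s$ is an earlier line or the constant $1$. Again only lines are counted. Thus $\Las(1)$ contains $\LS_+$, and a degree-$2D$ Sum-of-Squares refutation is a single step of $\Las(D)$.

\begin{theorem}[High degree]\label{thm:high}
There are a constant $\delta>0$ and an explicit family of unsatisfiable CNF formulas, with $N$ variables and $N^{O(1)}$ clauses, whose $\Las(\delta N^{1/9})$ refutations have length $2^{\Omega(N^{1/9})}$.
\end{theorem}

\section{Overview of proofs}\label{sec:overview}

We first reduce each main theorem to a lifting theorem and describe the ideas behind it. Formal definitions are in Section~\ref{sec:defs}.

\subsection{Constant-degree case}

\paragraph{Block-width.}
Let the variables of a formula $F$ be partitioned into blocks. The \emph{block-width} of a clause is the number of blocks in which it has a variable. The block-width of a Resolution refutation is the maximum over its clauses, and $\bw(F)$ is the minimum over all refutations of $F$. We start from the Atserias--M\"uller reduction, in the form given in~\cite[Lemma~3 and \S3.5]{GKMP20}.

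\begin{lemma}[\cite{AM20}]\label{lem:am}
Given an $n$-variate 3-CNF formula $F$, one can compute in polynomial time an unsatisfiable CNF formula $\RefF(F)$ and a partition of its variables into blocks, such that every clause has block-width $O(1)$ and the following hold.
\begin{itemize}
\item For satisfiable $F$, there is a Resolution refutation of $\RefF(F)$ of length $n^{O(1)}$ and block-width $O(1)$.
\item For unsatisfiable $F$, we have $\bw(\RefF(F))\geq n^{\Omega(1)}$.
\end{itemize}
\end{lemma}

\paragraph{Lifting block-width.}
The \emph{column-index} gadget $\Ind_m$ of~\cite{GKMP20} replaces a block of $\ell$ variables by an $\ell\times m$ matrix and a pointer to one of its columns. The whole block shares one pointer, so refutations of constant block-width stay short. We apply this gadget twice. Write $\res$ and $\cut_d$ for minimum refutation length in Resolution and in $\Cut(d)$.

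\begin{theorem}[Block lifting]\label{thm:lift}
Fix $d\geq2$. Let $F$ be an unsatisfiable CNF formula with $n$ blocks of $\ell$ variables, whose clauses have block-width at most $b$. There are powers of two $t\leq m\leq(2n\ell)^{O(1)}$, computable in polynomial time from $n$ and $\ell$, such that $\widehat F:=(F\circ\Ind_t)\circ\Ind_m$ satisfies
\[
m^{(\bw(F)-b)/(2d+2)}~\leq~\cut_d(\widehat F)~\leq~\res(\widehat F)~\leq~4m^{2\beta+3}\,|\Pi|
\]
for every Resolution refutation $\Pi$ of $F$ of length $|\Pi|$ and block-width $\beta$.
\end{theorem}

To obtain Theorem~\ref{thm:main}, pad the blocks of $\RefF(F)$ with unused variables until they have equal size, and let $\mathcal{A}(F)$ be the lifted formula. It is unsatisfiable and computable in polynomial time by Fact~\ref{fact:enc} below. Lemma~\ref{lem:am} and Theorem~\ref{thm:lift} give the two length bounds.

\paragraph{The obstacle.}
The lifting theorems of~\cite{GGKS20,GKMP20} walk from the contradiction towards an axiom. At each step they ask an adversary about the few blocks that matter to the two premises. One $\LS$ step, however, can use all earlier lines, and together they may involve every block. Breaking the step into binary steps creates quadratic inequalities, to which those theorems do not apply.

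\paragraph{Many parties give projections.}
The key idea of~\cite{GKMP20} is to give each \emph{row} of each matrix to a separate party. A linear inequality is a sum of contributions from the parties, so one can work with sets that are products over the rows. That paper uses products to show that the gadget attains every possible output.

We use them for a stronger conclusion. In a product set we can choose two values for each row, one with pointed-to bit $0$ and one with pointed-to bit $1$, and combine the choices freely. This defines a right inverse of the gadget in which every coordinate is a constant or a literal. We call it a \emph{projection}. Our Projection Lemma gives each line a projection whose image violates that line once a few blocks are fixed suitably.

A projection does not increase degrees, so we can substitute it into a whole inference and treat the terms $P_s$ one at a time. Each term has few premises, and the adversary can answer for all of those. The answers for different terms may contradict each other. The inner gadget makes this harmless: it lets us encode the answers by distributions that have the same moments up to degree $d$. Every term then has nonnegative expectation under a single distribution, and so does their sum.

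\paragraph{Relation to earlier techniques.}
The deletion process behind the Projection Lemma adapts the Column Cleanup of Garg, G\"o\"os, Kamath, and Sokolov~\cite{GGKS20} and its many-party version in~\cite{GKMP20}. Using a gadget to defeat low-degree proof lines goes back at least to Beame, Huynh, and Pitassi~\cite{BHP10}. Our distributions come from the usual linear construction of bounded independence~\cite{ABI86}, and the averaging step plays the role of the protection lemmas used for rank bounds~\cite{BGH06}. What is new is the use of projections to carry inferences with unboundedly many premises through a dag-like lifting argument.

\subsection{High-degree case}

Once the degree of a cut exceeds the length of a pointer, the cut can evaluate the gadget, and moments no longer hide anything. We therefore drop the inner gadget and start from a formula that is hard for Sum-of-Squares.

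A \emph{pseudo-expectation of degree $2e$} for a CNF formula $F$ is a linear functional $\pE$ on functions of degree at most $2e$ on the cube. It must satisfy $\pE[1]=1$, $\pE[f^2]\geq0$ whenever $\deg f\leq e$, and $\pE[\one_{\neg C}]=0$ for each clause $C$ of $F$. Here $\one_{\neg C}$ is the indicator that $C$ is false.

\begin{theorem}[Degree lifting]\label{thm:deglift}
Let $1\leq b\leq D\leq n$, and let $F$ be an $n$-variate $b$-CNF formula that has a pseudo-expectation of degree $8D$. Make each variable its own block, and let $m\geq(4n)^8$ be a power of two. Then every $\Las(D)$ refutation of $F\circ\Ind_m$ has length at least $m^{(D-b)/6}$.
\end{theorem}

\begin{lemma}[\cite{Gri01,Sch08}]\label{lem:gri}
The Tseitin contradictions on explicit constant-degree expanders with $n$ edges are unsatisfiable $O(1)$-CNF formulas with $n$ variables and $O(n)$ clauses, and they have pseudo-expectations of degree $\Omega(n)$.
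\end{lemma}

Apply Theorem~\ref{thm:deglift} to these formulas with $D=\Theta(n)$ and the least admissible $m$. The lifted formula has $N=n(m+\log m)=\Theta(n^9)$ variables and polynomially many clauses. This gives Theorem~\ref{thm:high}.

\paragraph{Scope.}
Both proofs need the lines that are kept for later use to be linear. They do not cover the systems $\LS^d$ of~\cite{GHP02} for $d\geq3$, in which nonlinear lines can be multiplied again without limit.

\section{Definitions}\label{sec:defs}

Logarithms are to base two unless indicated. In this section $F$ has $n$ blocks of $\ell$ variables $z_{ij}$, where $i\in[n]$ and $j\in[\ell]$. We write $B(C)$ for the set of blocks that a clause $C$ touches.

\subsection{Strategies}

A \emph{block assignment} gives values to all the variables in some set of blocks.

\begin{definition}
A \emph{$W$-strategy} for $F$ is a nonempty family $\calH$ of block assignments, each to at most $W$ blocks, such that:
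\begin{itemize}
\item no member of $\calH$ makes all the literals of a clause of $F$ false;
\item restricting a member to a subset of its blocks gives a member;
\item a member with fewer than $W$ blocks can be extended, within $\calH$, to any further block.
\end{itemize}
\end{definition}

The next fact is the block version of a theorem of Atserias and Dalmau~\cite{AD08}.

\begin{fact}\label{fact:strategy}
If $\bw(F)>W$, then $F$ has a $W$-strategy.
\end{fact}
\begin{proof}
Call a clause \emph{derivable} if it has a Resolution derivation from $F$ of block-width at most $W$. Let $\calH$ consist of the assignments to at most $W$ blocks that falsify no derivable clause. The empty clause is not derivable, so $\calH$ contains the empty assignment. The first two conditions are immediate.

For the third, suppose $\rho\in\calH$ has fewer than $W$ blocks and each extension of $\rho$ to block $i$ falsifies a derivable clause. Put these clauses at the leaves of a complete decision tree on block $i$. Label each inner node with the clause of a child if that clause omits the queried variable, and otherwise with the resolvent of the two children. Each label is falsified by $\rho$ together with the path to its node. So it touches at most $W$ blocks and is derivable. The label of the root is falsified by $\rho$, a contradiction.
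\end{proof}

\subsection{Block composition}

Let $m$ be a power of two, and identify $[m]$ with $\{0,1\}^{\log m}$. For each block $i$ introduce a \emph{pointer} $x_i\in[m]$, written in binary, and $\ell$ \emph{rows} $y^{ij}\in\{0,1\}^m$. An assignment $v=(x,y)$ to these variables encodes
\[
\Ind_m(v)~:=~z\in(\{0,1\}^\ell)^n,\qquad\text{where}\quad z_{ij}=y^{ij}_{x_i}.
\]
For a clause $C$ and $\alpha\in[m]^{B(C)}$, let $C[\alpha]$ be obtained by replacing each variable $z_{ij}$ with $y^{ij}_{\alpha_i}$. Define
\[
C^\alpha~:=~C[\alpha]\ \lor\bigvee_{i\in B(C)}(x_i\neq\alpha_i),
\]
where $(x_i\neq\alpha_i)$ is a clause on the $\log m$ bits of $x_i$. The formula $F\circ\Ind_m$ consists of all $C^\alpha$ with $C\in F$. It again has $n$ blocks: block $i$ contains $x_i$ and the rows $y^{ij}$. The following is immediate from the definition.

\begin{fact}\label{fact:enc}
An assignment $v$ falsifies some $C^\alpha$ if and only if $\Ind_m(v)$ falsifies $C$. Also $B(C^\alpha)=B(C)$. If $F$ has $|F|$ clauses, each of block-width at most $b$, then $F\circ\Ind_m$ has at most $|F|m^b$ clauses and can be written down in time polynomial in $n$, $\ell$, $m$, and $|F|m^b$.
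\end{fact}

\subsection{Projections}

\begin{definition}
A \emph{projection} for $\Ind_m$ is a map $\pi$ from $(\{0,1\}^\ell)^n$ to assignments $(x,y)$ such that $\Ind_m(\pi(z))=z$ for all $z$, and every bit of $\pi(z)$ is a constant or a literal of $z$.
\end{definition}

In particular, $\deg(P\circ\pi)\leq\deg P$ for every polynomial $P$.

\section{Constant-degree lifting}\label{sec:lift}

This section proves Theorem~\ref{thm:lift}. Let $h$ be the least positive integer with $2^h>(\ell+h)^d$, and put
\[
t:=2^h,\qquad \ell':=h+\ell t,\qquad m:=\text{the least power of two that is at least }(4n\ell')^8 .
\]
By the minimality of $h$ we have $t\leq2(\ell+h)^d$, so $t=O(\ell^d)$ for fixed $d$. The blocks of $F\circ\Ind_t$ have $\ell'$ variables each.

\paragraph{Upper bound.}
A Resolution step is a $\Cut(2)$ step, which gives the middle inequality. For the last inequality we follow~\cite{GKMP20}. We claim that a refutation $\Pi$ of any formula $F$, of block-width $\beta$, yields a refutation of $F\circ\Ind_m$ of length at most $2m^{\beta+1}|\Pi|$ and block-width at most $\beta+1$.

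We derive every $C^\alpha$ for every clause $C$ of $\Pi$, in order. Suppose $C$ is the resolvent of $C_1$ and $C_2$ on the variable $z_{ij}$, and let $B:=B(C_1)\cup B(C_2)=B(C)\cup\{i\}$. For each $\alpha\in[m]^B$, resolve the corresponding versions of $C_1$ and $C_2$ on $y^{ij}_{\alpha_i}$. This gives $C[\alpha]\lor\bigvee_{i'\in B}(x_{i'}\neq\alpha_{i'})$. If $i\in B(C)$, these are the required clauses. Otherwise, for each value of $\alpha$ on $B(C)$, eliminate the bits of $x_i$ with a binary tree of $m-1$ further steps. In total we use at most $2m^{\beta+1}$ steps for $C$, which proves the claim.

Applying the claim first with $t$ and then with $m\geq t$ gives $\res(\widehat F)\leq4m^{2\beta+3}|\Pi|$.

\paragraph{Lower bound.}
We need one lemma for each of the two gadgets. They are stated in Sections~\ref{sec:proj} and~\ref{sec:hide} and combined in Section~\ref{sec:proof}.

\subsection{Projections from halfspaces}\label{sec:proj}

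The first lemma concerns an arbitrary collection of lines and does not refer to any inference rule. We prove it in Section~\ref{sec:projproof}.

\begin{projlemma}
Consider $\Ind_m$ on $n$ blocks of $\ell$ bits, where $m\geq(4n\ell)^8$ is a power of two. Let $\mathcal{L}$ be a set of at most $S$ affine functions of its input bits, where $1\leq S\leq m^n$. Then there is a set $G$ of assignments such that every $L\in\mathcal{L}$ has
\begin{itemize}
\item a projection $\pi_L$ whose image lies in $G$, and
\item a set of blocks $I_L\subseteq[n]$ with $|I_L|\leq2\log_mS$,
\end{itemize}
with the following property. If $v\in G$ and $L(v)<0$, then $L(\pi_L(z))<0$ for every $z$ that agrees with $\Ind_m(v)$ on the blocks $I_L$.
\end{projlemma}

Note that one set $G$ serves all the lines, and that $I_L$ does not depend on $v$.

\subsection{Hiding a block}\label{sec:hide}

\begin{hidelemma}
Let $t=2^h>(\ell+h)^d$, and consider $\Ind_t$ on a single block of $\ell$ bits. There are distributions $\mu_\sigma$ on its inputs, one for each $\sigma\in\{0,1\}^\ell$, such that $\mu_\sigma$ is supported on $\Ind_t^{-1}(\sigma)$, and the marginal of $\mu_\sigma$ on any set of at most $d$ input bits does not depend on $\sigma$.
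\end{hidelemma}
\begin{proof}
Identify $[t]$ with $\mathbb{F}_2^h$. Start with the unit vectors $e_1,\ldots,e_h$, and choose $a_1,\ldots,a_\ell\in\mathbb{F}_2^h$ in turn so that no $a_j$ is a sum of at most $d-1$ earlier vectors. There are at most $(\ell+h)^{d-1}<2^h$ such sums, so this is possible. Any $d$ or fewer of the resulting $h+\ell$ vectors are linearly independent.

To sample from $\mu_\sigma$, pick the pointer $x\in\mathbb{F}_2^h$ uniformly at random. Set the entry in row $j$ and column $c$ to
\[
y^j_c~:=~\sigma_j+\langle a_j,\,c+x\rangle .
\]
Column $x$ equals $\sigma$, as required.

Now fix at most $d$ input bits. Let $J$ be the set of rows that they meet and $K$ the set of pointer bits among them, so $|J|+|K|\leq d$. Given $\sigma$ and $\sigma'$, linear independence provides $\xi\in\mathbb{F}_2^h$ with $\langle a_j,\xi\rangle=\sigma_j+\sigma'_j$ for $j\in J$ and $\xi_k=0$ for $k\in K$. The sample for $\sigma$ with pointer $x$ and the sample for $\sigma'$ with pointer $x+\xi$ agree on the chosen bits. Since $x+\xi$ is also uniform, the two marginals are equal.
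\end{proof}

\subsection{Proof of the lower bound}\label{sec:proof}

Fix a $\Cut(d)$ refutation of $\widehat F$ of length $S$. We have $\bw(F)\leq n$, so there is nothing to prove if $S>m^n$. Otherwise put
\[
w:=\lfloor2\log_mS\rfloor,\qquad W:=(d+1)w+b .
\]
It suffices to show that $\bw(F)\leq W$. Suppose not, and let $\calH$ be a $W$-strategy for $F$ given by Fact~\ref{fact:strategy}.

Apply the Projection Lemma to the outer gadget $\Ind_m$, with block size $\ell'$, and to the lines of the refutation. We obtain $G$, the projections $\pi_L$, and sets $I_L$ of size at most $w$. For an assignment $v$ to the variables of $\widehat F$, let $\dec(v):=\Ind_t(\Ind_m(v))$ be the assignment to $F$ that it encodes. Call a line $L$ \emph{alive} if some $v\in G$ satisfies
\[
L(v)<0\qquad\text{and}\qquad \dec(v)|_{I_L}\in\calH .
\]
We will use this definition in the following form:
\begin{equation}\label{eq:dead}
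\text{if $L'$ is not alive, $v\in G$, and $\dec(v)|_{I_{L'}}\in\calH$, then $L'(v)\geq0$.}
\end{equation}

\paragraph{Step 1: The last line is alive.}
The last line is $L=-1$. The strategy contains an assignment to the blocks $I_L$. Extend it to a total assignment $z$ and choose $u$ with $\Ind_t(u)=z$. Then $v=\pi_L(u)$ shows that $L$ is alive.

From now on, let $L$ be the \emph{first} line that is alive. Let $v^*$ witness this, and put $u^*:=\Ind_m(v^*)$ and $\rho:=\dec(v^*)|_{I_L}\in\calH$.

\paragraph{Step 2: Random points that violate $L$.}
For each total assignment $z$ that extends $\rho$, define a random assignment $U_z$ to the variables of $F\circ\Ind_t$. On the blocks in $I_L$ it equals $u^*$. Each other block $i$ is drawn independently from the distribution $\mu_{z_i}$ of the Hiding Lemma. Put $V_z:=\pi_L(U_z)$. These random points have two properties.
\begin{enumerate}[label=(\alph*)]
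\item With probability one, $V_z\in G$, $\dec(V_z)=z$, and $L(V_z)<0$.
\item If $\deg P\leq d$, then $\E[P(V_z)]$ is the same for all $z$ that extend $\rho$.
\end{enumerate}
Property (a) follows from the Projection Lemma, since $U_z$ agrees with $\Ind_m(v^*)$ on $I_L$ and $\Ind_t(U_z)=z$. For (b), the polynomial $P\circ\pi_L$ has degree at most $d$. Each of its monomials reads at most $d$ bits of each block. The blocks of $U_z$ are independent, and in each block the distribution of those bits does not depend on $z$.

\paragraph{Step 3: $L$ is not an axiom.}
Literals are never negative, so $L$ is not a literal. Suppose $L$ is the axiom for a clause of $\widehat F$ that comes from the clause $C$ of $F$. Since $w+b\leq W$, we can extend $\rho$ within $\calH$ to cover $B(C)$. Let $z$ be a total assignment that extends the result. Then $z$ satisfies $C$. By Fact~\ref{fact:enc}, applied twice, $V_z$ satisfies every clause of $\widehat F$ that comes from $C$. Hence $L(V_z)\geq0$, contradicting (a).

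\paragraph{Step 4: $L$ is not derived.}
Suppose $L$ is derived using the polynomials $P_s$. Fix one total assignment $z$ that extends $\rho$.

Consider a single $P_s$. The set $I_L$ and the sets $I_{L'}$ of its premises $L'$ together contain at most $(d+1)w\leq W$ blocks. Extend $\rho$ within $\calH$ to all of them, and extend the result to a total assignment $z_s$. The premises precede $L$, so none of them is alive. By (a) and~\eqref{eq:dead}, the point $V_{z_s}$ always satisfies all of them. Therefore $P_s(V_{z_s})\geq0$ always, and (b) gives
\[
\E[P_s(V_z)]~=~\E[P_s(V_{z_s})]~\geq~0 .
\]
Summing over $s$, we find an outcome of $V_z$ with $\sum_sP_s(V_z)\geq0$. The rule then says that $L(V_z)\geq0$ for this outcome, contradicting (a).

Every line is an axiom or is derived, so Steps 3 and 4 are contradictory. Thus $\bw(F)\leq W\leq(2d+2)\log_mS+b$. This proves Theorem~\ref{thm:lift}, given the Projection Lemma. \qed

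\subsection{Proof of Projection Lemma}\label{sec:projproof}

Let $R:=n\ell$ be the number of rows. We index rows by $r=(i,j)$ and write $x(r):=x_i$ for the pointer of row $r$. Every $L\in\mathcal{L}$ has the form
\[
L(x,y)~=~L^0(x)+\sum_rL^r(y^r).
\]
For each $L$ and $r$, order $\{0,1\}^m$ by increasing value of $L^r$, breaking ties in a fixed way. This order does not depend on $x$. Put
\[
k:=2n\log m+R+2,\qquad q:=2^{m-k}.
\]
We have $k\leq3R\log m$. Since $m\geq(4R)^8\geq2^{16}$, we also have $3R^2\leq m^{1/4}$ and $\log m\leq m^{1/4}$. Hence
\begin{equation}\label{eq:k}
Rk~\leq~\sqrt m .
\end{equation}

\paragraph{Step 1: Cleanup.}
We maintain a set $G^r\subseteq\{0,1\}^m$ for each row, initially the whole cube. Consider a triple $(L,x,z)$ with $L\in\mathcal{L}$, $x\in[m]^n$, and $z\in\{0,1\}^R$. In terms of the current sets $G^r$, define the following.
\begin{itemize}
\item Its \emph{fiber} in row $r$ is the set of $g\in G^r$ whose bit at position $x(r)$ equals $z_r$.
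\item Its \emph{cap} in row $r$ consists of the first $q$ elements of this fiber, in the order given by $L^r$.
\item The number $\tau^r(L,x,z)$ is the largest value of $L^r$ on this cap.
\end{itemize}
The triple is \emph{violated} if $L(x,y)<0$ for some $y$ that has every row in its fiber. It is \emph{bad} if it is violated and yet
\begin{equation}\label{eq:bad}
L^0(x)+\sum_r\tau^r(L,x,z)~\geq~0 .
\end{equation}
As long as there is a bad triple, pick one and delete its cap from $G^r$ for every $r$.

After this deletion, every element left in the fiber in row $r$ has $L^r$-value at least the old $\tau^r(L,x,z)$. By~\eqref{eq:bad} the triple is no longer violated, and further deletions cannot change that. So each triple is picked at most once. There are at most $Sm^n2^R\leq2^{k-2}$ triples, so each $G^r$ loses at most $2^{k-2}q=2^{m-2}$ elements. Every fiber therefore keeps at least $2^{m-1}-2^{m-2}\geq q$ elements, and caps are well defined throughout.

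From now on $G^r$ denotes the final set, for which no triple is bad. The cleanup ranged over all $x$, so these sets are fixed before we choose the pointers.

\paragraph{Step 2: Choosing the pointers.}
Let $K^r_L$ consist of the first $q$ elements of the whole set $G^r$, in the order given by $L^r$. Say that a position in $[m]$ is \emph{frozen} for $(L,r)$ if all the strings in $K^r_L$ have the same bit there. Since $|K^r_L|=2^{m-k}$, at most $k$ positions are frozen. For $x\in[m]^n$ define
\[
I_L~:=~\{\,i\in[n]:\ x_i\text{ is frozen for }(L,(i,j))\text{ for some }j\in[\ell]\,\}.
\]
Choose $x$ uniformly at random. For fixed $L$, the events $i\in I_L$ are independent, and each has probability at most $\ell k/m$. With $w:=\lfloor2\log_mS\rfloor$, inequality~\eqref{eq:k} gives
\[
\Pr[\,|I_L|\geq w+1\,]~\leq~(n\ell k/m)^{w+1}~\leq~m^{-(w+1)/2}~<~1/S .
\]
By a union bound, some $x$ has $|I_L|\leq w$ for all $L\in\mathcal{L}$. Fix this $x$, and put $G:=\{x\}\times\prod_rG^r$.

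\paragraph{Step 3: The projections.}
For $c\in\{0,1\}$, let $g^{r,c}_L$ minimize $L^r$ among the elements of $G^r$ whose bit at position $x(r)$ is $c$. Define
\[
\pi_L(z)~:=~\bigl(x,\ (g^{r,z_r}_L)_r\bigr).
\]
The image lies in $G$, and $\Ind_m(\pi_L(z))=z$. Each bit of row $r$ depends only on $z_r$, so it is a constant or a literal. Thus $\pi_L$ is a projection.

Suppose $v\in G$ and $L(v)<0$. Put $z^*:=\Ind_m(v)$ and $\tau^r:=\tau^r(L,x,z^*)$. The triple $(L,x,z^*)$ is violated and is not bad, so
\begin{equation}\label{eq:good}
L^0(x)+\sum_r\tau^r~<~0 .
\end{equation}
Let $z$ agree with $z^*$ on the blocks $I_L$. We claim that $L^r(g^{r,z_r}_L)\leq\tau^r$ for every row $r=(i,j)$.
\begin{itemize}
\item If $i\in I_L$, then $z_r=z^*_r$. So $g^{r,z_r}_L$ minimizes $L^r$ over the fiber of $(L,x,z^*)$, and this fiber contains the cap.
\item If $i\notin I_L$, then position $x_i$ is not frozen for $(L,r)$, so some $g\in K^r_L$ has the bit $z_r$ there. The cap is a set of $q$ elements of $G^r$, while $K^r_L$ consists of the $q$ smallest. Hence $L^r(g^{r,z_r}_L)\leq L^r(g)\leq\tau^r$.
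\end{itemize}
Summing over the rows and using~\eqref{eq:good} gives $L(\pi_L(z))<0$. \qed

\section{High-degree lifting}\label{sec:high}

This section proves Theorem~\ref{thm:deglift}. Let $\pE$ be a pseudo-expectation of degree $8D$ for $F$. Suppose for contradiction that $F\circ\Ind_m$ has a $\Las(D)$ refutation of length $S<m^{(D-b)/6}$. Apply the Projection Lemma with $\ell=1$ to its lines. Every set $I_L$ then has size at most $w:=\lfloor2\log_mS\rfloor$, and $3w+b\leq D$.

\subsection{Strategies from pseudo-expectations}

For a partial assignment $\rho$, let $\one_\rho$ be the indicator of the subcube that it defines. Let $\calH$ consist of the assignments $\rho$ to at most $D$ variables with $\pE[\one_\rho]>0$.

If $\rho$ assigns at most $4D$ variables, then $\pE[\one_\rho]=\pE[\one_\rho^2]\geq0$. Also, $\one_\rho$ is the sum of the indicators of its extensions to any larger set of variables. Together with $\pE[1]=1$ and $\pE[\one_{\neg C}]=0$, this shows that $\calH$ is a $D$-strategy for $F$.

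We use two further observations. First, if $\tau\notin\calH$ assigns at most $D$ variables, then $\pE[\one_\tau^2]=0$. The Cauchy--Schwarz inequality for the positive semidefinite form $(f,g)\mapsto\pE[fg]$ then gives
\begin{equation}\label{eq:null}
\pE[\one_\tau f]=0\qquad\text{whenever }\deg f\leq4D .
\end{equation}
Second, on any subcube an affine function $A$ can be written as
\begin{equation}\label{eq:affine}
A~=~c_0+\sum_ic_i\lambda_i ,
\end{equation}
where $c_0$ is the minimum of $A$ on that subcube, each $c_i\geq0$, and each $\lambda_i$ is a literal.

\subsection{Proof of the lower bound}

Define \emph{alive} as in Section~\ref{sec:proof}, now with $\dec:=\Ind_m$. Statement~\eqref{eq:dead} holds as before, and the last line is again alive. Let $L$ be the first line that is alive, with witness $v^*$. Put $\rho:=\dec(v^*)|_{I_L}\in\calH$ and $\pi:=\pi_L$. By the Projection Lemma, $L(\pi(z))<0$ for every $z$ that extends $\rho$.

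\paragraph{Axioms and semantic steps.}
The line $L$ is not a literal. If it is the axiom for a clause that comes from $C\in F$, extend $\rho$ within $\calH$ to the variables of $C$. If it is derived semantically from $L'$ and $L''$, extend $\rho$ within $\calH$ to $I_{L'}\cup I_{L''}$. Both extensions exist because $3w+b\leq D$. Let $z$ be any total assignment that extends the result. Then $L(\pi(z))\geq0$, by Fact~\ref{fact:enc} in the first case and by~\eqref{eq:dead} in the second. This is a contradiction.

\paragraph{Sum-of-squares steps.}
The remaining possibility is that $L=\sum_sQ_s^2A_sB_s$ as in~\eqref{eq:las}. Compose this identity with $\pi$, multiply it by $\one_\rho$, and apply $\pE$. We show that the left side is negative and that every term on the right side is nonnegative.

The affine function $-L\circ\pi$ is strictly positive on the subcube of $\rho$. So~\eqref{eq:affine} applies to it with $c_0>0$, and
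\[
-\pE[\one_\rho\cdot(L\circ\pi)]~=~c_0\,\pE[\one_\rho]+\sum_ic_i\,\pE[(\one_\rho\lambda_i)^2]~>~0 .
\]

Now take one term $Q^2AB$ on the right, and put $f:=(Q^2AB)\circ\pi$. Then $\deg f\leq2D+2\leq4D$. Let $I:=I_L\cup I_A\cup I_B$, where the constant $1$ contributes the empty set, so $|I|\leq3w\leq D$. Write $\one_\rho=\sum_\tau\one_\tau$, with $\tau$ ranging over the extensions of $\rho$ to $I$.
\begin{itemize}
\item If $\tau\notin\calH$, then $\pE[\one_\tau f]=0$ by~\eqref{eq:null}.
\item If $\tau\in\calH$, then~\eqref{eq:dead} shows that $A\circ\pi$ and $B\circ\pi$ are nonnegative on the subcube of $\tau$. Expand both by~\eqref{eq:affine}. This writes $\one_\tau f$ as a nonnegative combination of the functions
\[
\one_\tau\,\lambda\,\lambda'\,(Q\circ\pi)^2~=~\bigl(\one_\tau\,\lambda\,\lambda'\,(Q\circ\pi)\bigr)^2,
\]
where each of $\lambda,\lambda'$ is a literal or $1$. The function being squared has degree at most $2D+2\leq4D$. Hence $\pE[\one_\tau f]\geq0$.
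\end{itemize}
So $\pE[\one_\rho f]\geq0$ for every term. This contradiction proves Theorem~\ref{thm:deglift}. \qed

\end{document}
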